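\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Det}{\mathrm{Det}}
\newcommand{\adj}{\mathrm{adj}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\mc}[1]{\mathcal{#1}}

\title{The Determinant Has Small Multilinear Circuits,\\ but None That Are Small and Shallow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every algebraic circuit of polynomial size and degree can be converted to one of polynomial size and depth $O(\log^2 n)$. We show that no such theorem holds for multilinear circuits, that is, circuits in which every gate computes a multilinear polynomial.

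Formally, over every field, the $n\times n$ determinant has a multilinear circuit of size $O(n^4)$, while each of its polynomial-sized multilinear circuits has product-depth $n^{\Omega(1)}$. The previous depth lower bound was $\Omega(\log n)$. The upper bound is an observation about a classical recurrence. The lower bound combines a random restriction with the recent Euclidean pricing theorem for tensors.

These bounds have the following consequences.
\begin{enumerate}
\item \textbf{Depth-reduction}: Multilinear circuits cannot be reduced to depth $n^{o(1)}$ at polynomial cost. Moreover, for every $\Delta=n^{o(1)}$, polynomial-sized multilinear circuits of product-depth $O(\Delta\log^2 n)$ are stronger than those of product-depth $\Delta$.
\item \textbf{Separation from syntactic multilinearity}: Multilinear circuits are superpolynomially stronger than syntactically multilinear circuits, although the two notions agree for formulas.
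\item \textbf{Separation from general circuits}: General circuits of depth $O(\log^2 n)$ can be superpolynomially smaller than multilinear circuits of depth $n^{o(1)}$.
\end{enumerate}
\end{abstract}

\section{Introduction}

One of the basic facts of Algebraic Complexity theory is that efficient computation can be parallelized. Brent~\cite{Brent} showed that a formula of size $s$ can be converted to one of size $s^{O(1)}$ and depth $O(\log s)$. Valiant, Skyum, Berkowitz and Rackoff~\cite{VSBR} showed that a circuit of size $s$ for a polynomial of degree $r$ can be converted to one of size $\poly(s,r)$ and depth $O(\log r\log(sr))$.

Many of the central polynomials of the area are multilinear, including the Determinant, the Permanent and Iterated Matrix Multiplication. It is natural to ask that they be computed by \emph{multilinear} formulas and circuits, in which every intermediate polynomial is multilinear as well~\cite{NW,Raz09}. How much depth-reduction survives this requirement?

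For formulas the answer is known. Brent's theorem preserves multilinearity, and Chillara, Limaye and Srinivasan~\cite{CLS} proved that the depth $O(\log s)$ is then optimal. For circuits, Raz and Yehudayoff~\cite{RY08} extended the theorem of~\cite{VSBR} to \emph{syntactically} multilinear circuits, where the subcircuits feeding a product gate must not read a common variable. A multilinear circuit need not have this property, since a variable may be read, cancelled, and read again. It has been open whether this freedom adds any power (see~\cite{RSY,SY}), and whether circuits that use it can be parallelized.

We answer both questions, using the determinant $\Det_n$ of the $n\times n$ matrix of variables. Our first result is an upper bound.

\begin{theorem}\label{thm:ub}
Over every field, $\Det_n$ has a multilinear circuit of size $O(n^4)$ and product-depth\footnote{The product-depth is the largest number of product gates on a path from an input to the output. It is at most the depth, so our lower bounds also apply to depth.} at most $n$.
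\end{theorem}

The algorithm behind Theorem~\ref{thm:ub} is not new. It is a division-free form of the Le Verrier--Faddeev recurrence, close to the one studied by Ikenmeyer~\cite{Ike}. The point is that all its intermediate polynomials are multilinear, which we have not seen noted before. Our main theorem says that polynomial depth is unavoidable.

\begin{theorem}\label{thm:lb}
Over every field, a multilinear circuit of product-depth $\Delta$ for $\Det_n$ has size
\[
n^{\Omega\left(\left(\log n/\log(\Delta+\log n)\right)^{1/4}\right)}.
\]
In particular, for fixed $C$ and large $n$, a multilinear circuit of size $n^C$ for $\Det_n$ has product-depth $n^{\Omega(1/C^4)}$.
\end{theorem}

We now describe what the two theorems say about multilinear computation in general.

\subparagraph*{Depth Reduction.} Any transformation that takes multilinear circuits of size $s$ to multilinear circuits of depth $s^{o(1)}$ must increase the size superpolynomially. Thus the multilinear analogue of $\mathrm{VP}=\mathrm{VNC}^2$ is false, and it stays false if $\log^2 n$ is replaced by any subpolynomial function. Applying the same arguments to other coefficients of the characteristic polynomial, we obtain a depth hierarchy throughout this range (Corollary~\ref{cor:hier}).

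\subparagraph*{Multilinear vs.\ syntactically multilinear circuits.} Syntactically multilinear circuits can be parallelized, and the circuit of Theorem~\ref{thm:ub} cannot. The two models are therefore not polynomially equivalent (Corollary~\ref{cor:syn}).

\subparagraph*{Multilinear vs.\ general circuits.} The determinant has general circuits of polynomial size and depth $O(\log^2 n)$. So multilinearity can force an exponential increase in the depth of polynomial-sized circuits. A separation between general and multilinear formulas at product-depth $o(\log s)$, in characteristic zero, was proved in~\cite{CLS}. We do not separate general and multilinear circuits of \emph{unrestricted} depth. Theorem~\ref{thm:ub} shows that the determinant cannot be used to do so.

\subparagraph*{Related Work.} Raz~\cite{Raz09} proved that multilinear formulas for $\Det_n$ have size $n^{\Omega(\log n)}$. A multilinear circuit of size $s$ and product-depth $\Delta$ unfolds into a multilinear formula of size $s^{O(\Delta)}$, so polynomial size requires $\Delta=\Omega(\log n)$. Raz and Yehudayoff~\cite{RY09} proved exponential lower bounds at constant depth. Chillara, Engels, Limaye and Srinivasan~\cite{CELS} proved a near-optimal depth hierarchy for small product-depths. These results bound the rank of the partial derivative matrix, and for very small $\Delta$ they are stronger than Theorem~\ref{thm:lb}. That method stops at polylogarithmic depth, because some polynomials of full rank under every balanced partition have syntactically multilinear circuits of polynomial size and depth $O(\log^2 n)$~\cite{Raz06,RY08}. For syntactically multilinear circuits of any depth, it gives an almost quadratic lower bound~\cite{RSY,AKV}.

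In November 2026, Anthropic and OpenAI announced superpolynomial lower bounds for general circuits; see the account in~\cite{Raz26}. Such bounds cannot apply to the determinant, but we use one of the tools from this work, the Euclidean pricing theorem of OpenAI~\cite{OAI}. It is the only deep result on which our lower bound depends. Two further ideas come from the same source, as presented by Raz~\cite{Raz26} in his lower bounds for non-commutative circuits: placing correlated indices at antipodal points, and bounding prices by routing wires through auxiliary points. The closest work to ours is that of Zhu, Ren and Liu~\cite{ZRL}, who use prices against sums of ordered set-multilinear branching programs and sums of tree tensor networks. In these models each block of variables is kept together, whereas a multilinear circuit may split it arbitrarily.

\subparagraph*{Proof Overview.} The proof has two steps, like the formula lower bounds of~\cite{Raz09,CLS}.

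The first step is a product lemma. We write the output of a multilinear circuit of size $s$ and product-depth $\Delta$ as a sum of $m\le s^{\Delta+1}$ products $GG'$, where $G$ and $G'$ use complementary, balanced sets of variables. Such decompositions are standard. We also keep track of the fact that $G$ and $G'$ have general circuits of size $\poly(s)$, whatever the value of $\Delta$. The depth is used only to bound the number of partitions.

In the second step, we restrict the matrix at random so that the polynomial becomes a product of $d$ bilinear expressions $u_c^{\top}W_cv_c$. This polynomial is easy, but if $m$ is much smaller than $2^d$, the circuit cannot have adapted its partitions to the restriction. We view the polynomial as a tensor, placing $W_c$ at the unit vector $e_c$ and both $u_c$ and $v_c$ at $-e_c$. Its price is then as large as the format allows.

We split each product $GG'$ into two pieces, and show that both are cheaper. In the first piece, $u_c$ and $v_c$ are read by the same factor for most $c$. Few monomials are compatible with this, so the information at the points $-e_c$ can be compressed. (This is why we need triples: two of the three blocks must share a point.) In the second piece, $u_c$ and $v_c$ are often read by different factors. Here we break $G$ and $G'$ into products of constant-degree polynomials, using their small circuits. Many of these polynomials read blocks whose positions do not sum to zero, and moving them away from the origin shortens the wires. The two savings together force $m$ to be nearly exponential in $d$, and we may take $d=n^{\Omega(1)}$.

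\section{Preliminaries}

\subsection{Basic setup}

Throughout, $\F$ is an arbitrary field and logarithms are to base $2$. Let $X=\{x_{i,j}\mid i,j\in[n]\}$, and let $M_r=(x_{i,j})_{i,j\le r}$ for $0\le r\le n$. Define the polynomials $\chi_{r,D}$ by
\[
\det(I+tM_r)=\sum_{D\ge0}\chi_{r,D}\,t^D .
\]
So $\chi_{n,D}$ is the sum of the principal $D\times D$ minors of $M_n$, and $\chi_{n,n}=\Det_n$.

We also view $x_{i,j}$ as the label of the edge $(i,j)$ in the complete directed graph on $[n]$, with loops. Then $\chi_{n,D}$ is a sum over all families of vertex-disjoint cycles that cover exactly $D$ vertices. A family contributes the product of its labels, with a factor $-1$ for each cycle of even length.

For $R\subseteq X$, we write $g|_R$ for the polynomial obtained from $g$ by setting the variables outside $R$ to zero.

\subsection{Multilinear circuits}

Gates have unbounded fan-in, and a sum gate computes an arbitrary linear combination of its children. There are no parallel edges. The \emph{size} of a circuit is its number of gates, including inputs. A circuit is \emph{multilinear} if every gate computes a multilinear polynomial. It is \emph{syntactically multilinear} if no variable labels an input below two different children of a product gate.

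Degrees in each variable add under multiplication. Hence, if a product gate of a multilinear circuit computes a non-zero polynomial, the polynomials computed by its children depend on pairwise disjoint sets of variables.

\begin{lemma}[Raz and Yehudayoff~\cite{RY08}]\label{lem:RY}
If a polynomial of degree $r$ has a syntactically multilinear circuit of size $s$, then it has one of size $\poly(s,r)$ and depth $O(\log r\log s)$.
\end{lemma}

The case $D=n$ of the next lemma is Theorem~\ref{thm:ub}.

\begin{lemma}\label{lem:ub}
For $1\le D\le n$, the polynomial $\chi_{n,D}$ has a multilinear circuit of size $O(n^3D)$ and product-depth at most $D$.
\end{lemma}

\begin{proof}
For $j\le r$, let $b_{r,k}(j)$ be the coefficient of $t^k$ in entry $(j,r)$ of the adjugate of $I+tM_r$. Up to sign, this entry is the minor obtained by deleting row $r$ and column $j$. Therefore
\begin{equation}\label{eq:free}
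\text{$b_{r,k}(j)$ is multilinear and does not depend on any variable in column $j$.}
\end{equation}
Also, $b_{r,k}(r)=\chi_{r-1,k}$. Compare coefficients of $t^k$ in the last column of the identity
\[
(I+tM_r)\cdot\adj(I+tM_r)=\det(I+tM_r)\cdot I.
\]
For $k\geq1$ this gives
\[
b_{r,k}(i)=-\sum_{j\le r}x_{i,j}\,b_{r,k-1}(j)\quad(i<r),\qquad
\chi_{r,k}=\chi_{r-1,k}+\sum_{j\le r}x_{r,j}\,b_{r,k-1}(j).
\]
The initial values $b_{r,0}(i)$, $\chi_{r,0}$ and $\chi_{0,k}$ are constants.

These recurrences, for $r\le n$ and $k\le D$, form a circuit with $O(n^3D)$ gates. The quantities with second subscript $k$ have product-depth at most $k$. Every product gate computes some $x_{i,j}\,b_{r,k-1}(j)$, which is multilinear by~\eqref{eq:free}. Sums of multilinear polynomials are multilinear.
\end{proof}

The circuit relies on cancellation. For example,
\[
b_{3,2}(1)=x_{1,1}x_{1,3}+x_{1,2}x_{2,3}-x_{1,3}(x_{1,1}+x_{2,2})
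\]
is computed from $x_{1,1}$ but does not depend on it. At the next step it is multiplied by $x_{1,1}$.

We also need the reduction of general circuits to depth four~\cite{AV,Koi,Tav}, in a form that bounds the number of distinct factors. We include the proof, which uses the gate quotients of~\cite{VSBR}.

\begin{lemma}\label{lem:four}
Let $G$ have a circuit of size $s$, let $k\ge2$ be even, and let $D_0\ge1$. There is a set $\mc Q$ of $\poly(s,D_0)$ homogeneous polynomials, of degrees between $1$ and $k$, with the following property. For $1\le D\le D_0$, the degree-$D$ component of $G$ is a linear combination of products of at most $1+4D/k$ members of $\mc Q$, each product having degree $D$.
\end{lemma}

\begin{proof}
By standard homogenization~\cite{SY}, the components in question are gates of a circuit of size $\poly(s,D_0)$ of the following form. Every gate has a positive degree and computes a homogeneous polynomial of that degree, possibly zero. It is a variable, a linear combination of gates of the same degree, or a product $w=w_Lw_R$ with $\deg w_L\le\deg w_R$.

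A \emph{heavy path} moves from a sum gate to any child, and from a product gate $w$ to $w_R$. Its weight is the product of the coefficients on its sum edges and of the polynomials $w_L$ for its steps $w\to w_R$. Let $[u:w]$ be the total weight of the heavy paths from $u$ to $w$. It is homogeneous of degree $\deg u-\deg w$. Let $\mc Q$ consist of all gates and all polynomials $[u:w]$ whose degree is between $1$ and $k$.

Put $h=k/2$. Let $\phi(D)=1$ for $D\le 2h$, and $\phi(D)=2D/h-1$ otherwise. We show by induction that a gate $u$ of degree $D$ is a linear combination of products of at most $\phi(D)\le1+4D/k$ members of $\mc Q$.

This is clear for $D\le2h$. For $D>2h$, every heavy path from $u$ to an input contains exactly one product gate $w$ with $D-\deg w\le h<D-\deg w_R$. Summing over the gates with this property,
\[
u=\sum_w[u:w]\,w_L\,w_R .
\]
Here $[u:w]$ is a scalar or lies in $\mc Q$. Let $a=\deg w_L$ and $b=\deg w_R$, so that $a\le b<D-h$ and $a+b\le D$. It remains to check that $1+\phi(a)+\phi(b)\le 2D/h-1$. If $b\le2h$, the left side is $3$. If $a\le2h<b$, it is $1+2b/h$. If $a>2h$, it is $2(a+b)/h-1$. The inequality holds in all three cases.
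\end{proof}

\subsection{Euclidean prices}

A \emph{placed tensor} is a tensor over $\F$ together with a point of $\R^d$ for each of its indices. Indices at the same point are treated as one combined index, and an index with a single value may be added or removed at any point. A \emph{wire of dimension $q$} is the $q\times q$ identity matrix with its two indices placed at two points. For a finite set $S\subseteq\R^d$, let
\[
\delta(S)=\sqrt{2\pi}\;\E\Big[\max_{y\in S}\langle g,y\rangle\Big],
\]
where $g$ is a standard Gaussian vector. We use the pricing theorem in the form given in~\cite[Section~4]{Raz26}.

\begin{theorem}[OpenAI~\cite{OAI}; see {\cite[Theorems 1 and 2]{Raz26}}]\label{thm:price}
For every field $\F$ and every $d\geq 1$, there is a function $H$ on placed tensors, called the \emph{price}, with the following properties. We have $H(0)=-\infty$, and $H(T)$ is a non-negative real for $T\neq0$. Moreover:
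\begin{enumerate}
\item $H(T\otimes T')=H(T)+H(T')$, where every index keeps its position.
\item Applying a linear map to the combined index at each point does not increase $H$.
\item A wire of dimension $q$ between $y$ and $y'$ has price $\|y-y'\|\log q$.
\item If $T_1,\ldots,T_m$ have the same format and placement, with all indices in the finite set $S$, then $H(\sum_iT_i)\le\max_iH(T_i)+\delta(S)\log m$.
\end{enumerate}
\end{theorem}

Our upper bounds on prices come from networks. A \emph{network} is a finite graph whose vertices are placed at points of $\R^d$, not necessarily distinct. Each edge $e$ has a finite alphabet $\Sigma_e$ and a Euclidean length $\len(e)$. Each vertex holds a tensor with one index for each incident edge, and possibly some \emph{output} indices. The network computes a placed tensor on the output indices: the sum, over all assignments of symbols to the edges, of the product of the vertex tensors.

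This tensor is obtained by applying linear maps at the vertices to a product of wires, one for each edge. By items 1--3, its price is at most
\begin{equation}\label{eq:net}
\sum_e\len(e)\log|\Sigma_e| .
\end{equation}

We need a version of~\eqref{eq:net} in which different symbols have different costs. Call an assignment $\sigma$ of symbols to edges \emph{live} if no vertex tensor becomes identically zero when its edge indices are fixed according to $\sigma$. The proof below is the method of types from information theory.

\begin{lemma}\label{lem:kraft}
Suppose a network computes $T$, and each edge has a cost function $\kappa_e:\Sigma_e\to\R$ with $\sum_{a\in\Sigma_e}2^{-\kappa_e(a)}\le1$. If every live assignment $\sigma$ satisfies $\sum_e\len(e)\,\kappa_e(\sigma_e)\le K$, then $H(T)\le K$.
\end{lemma}

\begin{proof}
Assume $T\ne0$. The tensor $T^{\otimes N}$ is computed on the same graph, with alphabets $\Sigma_e^N$ and the $N$th tensor powers of the vertex tensors. The \emph{profile} of an assignment records how often each symbol occurs in the string on each edge. With the network fixed, there are $N^{O(1)}$ profiles. Write $T^{\otimes N}=\sum_\pi T_\pi$, where $T_\pi$ is the contribution of the assignments with profile $\pi$.

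The tensor $T_\pi$ is computed by restricting each edge $e$ to the strings with the prescribed symbol counts. All these strings have the same total cost, which we call $\kappa_e(\pi)$. The sum of $2^{-\text{cost}}$ over $\Sigma_e^N$ is at most $1$, so there are at most $2^{\kappa_e(\pi)}$ such strings. By~\eqref{eq:net},
\[
H(T_\pi)\le\sum_e\len(e)\,\kappa_e(\pi).
\]
If $T_\pi\ne0$, then $\pi$ is the profile of some $N$-tuple of live assignments, so the right side is at most $NK$. Items 1 and 4 of Theorem~\ref{thm:price} give $N\cdot H(T)\le NK+O(\log N)$. Divide by $N$ and let $N\to\infty$.
\end{proof}

\section{Lower bounds for multilinear circuits computing $\Det_n$}

All our lower bounds follow from the next statement.

\begin{theorem}\label{thm:main}
There is an absolute constant $0<\gamma<1$ such that the following holds. Let $k$ be even, with $2\le k\le d$ and $k^2\log(3d)\le\gamma\log n$. Let $f\in\F[X]$ be a multilinear polynomial whose degree-$3d$ component is $\chi_{n,3d}$. If $f$ has a multilinear circuit of size $s\le n^{\gamma\sqrt k}$ and product-depth $\Delta$, then
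\[
\Delta\log s\ \ge\ \frac{d}{400\sqrt{\log(2d)}} .
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:lb} from Theorem~\ref{thm:main}]
Take a multilinear circuit of size $s$ and product-depth $\Delta$ for $\Det_n$, with $n$ large. Replace each $x_{i,i}$ by $1+x_{i,i}$. The result is a multilinear circuit of size $s'\le3s$ and the same product-depth. It computes $\det(I+M_n)=\sum_D\chi_{n,D}$.

Put $\lambda=\Delta+\lceil\log n\rceil$ and $d=\lambda^6$. Let $k\geq 0$ be the largest even integer with $k^2\log(3d)\le\gamma\log n$. If $k=0$, then $\log n/\log\lambda=O(1)$ and the claimed bound follows from $s\ge n$.

Otherwise $k=\Theta(\sqrt{\log n/\log\lambda})$ and $k\le d$. If $s'\le n^{\gamma\sqrt k}$, then $\log s'\le\lambda^2$, so
\[
\Delta\log s'\le\lambda^3<\frac{d}{400\sqrt{\log(2d)}},
\]
contrary to Theorem~\ref{thm:main}. Hence $s^2\ge 3s>n^{\gamma\sqrt k}$, which is the claimed bound.

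If $s\le n^C$, the bound gives $\log n/\log\lambda=O(C^4)$. For large $n$ this means $\Delta\ge n^{\Omega(1/C^4)}$.
\end{proof}

\begin{corollary}[No depth-reduction for multilinear circuits]\label{cor:nodr}
The family $\Det_n$ has polynomial-sized multilinear circuits, and polynomial-sized general circuits of depth $O(\log^2n)$. Its multilinear circuits of product-depth $n^{o(1)}$ have size $n^{\omega(1)}$.
\end{corollary}

\begin{proof}
Use Theorem~\ref{thm:ub}, the depth-reduction of~\cite{VSBR}, and Theorem~\ref{thm:lb}, respectively.
\end{proof}

\begin{corollary}[Separation of the two notions of multilinearity]\label{cor:syn}
Over every field, multilinear circuits cannot be simulated by syntactically multilinear circuits with a polynomial increase in size.
\end{corollary}

\begin{proof}
Apply such a simulation to the circuit of Theorem~\ref{thm:ub}, and then apply Lemma~\ref{lem:RY}. The resulting circuit contradicts Corollary~\ref{cor:nodr}.
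\end{proof}

\begin{corollary}[Depth hierarchy]\label{cor:hier}
Let $1\le\Delta=\Delta(n)\le n^{o(1)}$ and $d=\Delta\lceil\log n\rceil^2$. Then $\chi_{n,3d}$ has a multilinear circuit of size $O(n^4)$ and product-depth $O(\Delta\log^2n)$, while its multilinear circuits of product-depth $\Delta$ have size $n^{\omega(1)}$.
\end{corollary}

\begin{proof}
The upper bound is Lemma~\ref{lem:ub}. For the lower bound, fix $C$ and an even constant $k\ge(C/\gamma)^2$. Since $\log d=o(\log n)$, the conditions on $k$ in Theorem~\ref{thm:main} hold for large $n$. A circuit of size at most $n^C$ would then satisfy $C\Delta\log n\ge d/(400\sqrt{\log(2d)})$. This is false for large $n$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\subsection*{Step 1 -- The product lemma}

Call $P\subseteq X$ \emph{balanced} if $|X|/3\le|P|\le2|X|/3$.

\begin{lemma}\label{lem:prod}
Let $n\geq 2$, and let $f\in\F[X]$ have a multilinear circuit of size $s\ge2$ and product-depth $\Delta$. Then $f=\sum_{i=1}^mG_iG_i'$ with $m\le s^{\Delta+1}$, where for each $i$:
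\begin{enumerate}
\item there is a balanced set $P_i$ such that $G_i\in\F[P_i]$ and $G_i'\in\F[X\setminus P_i]$;
\item $G_i$ and $G'_i$ have circuits of size at most $2s^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{restricted gate} is a polynomial $g|_R$, where $g$ is computed at a gate and $R\subseteq X$. It has a circuit of size at most $s$. We prove the following by induction on $j$.

\begin{quote}
Let $g$ be computed at a gate of product-depth at most $j$, and let $|R|>2|X|/3$. Then $g|_R$ is a sum of at most $s^{j+1}$ terms $GG'$. In each term, $G\in\F[P]$ and $G'\in\F[R\setminus P]$ for some balanced $P\subseteq R$. Each of $G$ and $G'$ is a scalar times a product of at most $(j+1)s$ restricted gates.
\end{quote}

The polynomial $g$ is a linear combination of at most $s$ polynomials, each computed at an input or at a product gate of product-depth at most $j$. It suffices to write each of these, restricted to $R$, with at most $s^j$ terms.

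An input needs one term: choose any balanced $P\subseteq R$ and put the input in the appropriate factor. A product gate that computes zero needs no terms.

Now consider a non-zero product $g_1\cdots g_\ell$. Its factors depend on disjoint sets of variables. So we can partition $R$ into possibly empty sets $R_1,\ldots,R_\ell$ such that $g_i|_R=g_i|_{R_i}$ for all $i$.

\subparagraph*{Case 1:} Some $R_i$ has more than $2|X|/3$ elements. Apply the induction hypothesis to $g_i$ and $R_i$. In each of the at most $s^j$ terms, multiply $G'$ by the other $\ell-1\le s$ restricted gates.

\subparagraph*{Case 2:} Every $R_i$ has at most $2|X|/3$ elements. Then some union $P$ of these sets is balanced. Indeed, either one set has at least $|X|/3$ elements, or we can add sets one at a time until the union first reaches that size. Let $G$ be the product of the corresponding $g_i|_{R_i}$, and let $G'$ be the product of the others. This is a single term.

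\medskip
This completes the induction. Now take the output gate and $R=X$. Since $\Delta+1\le s$, each factor has a circuit of size at most $(\Delta+1)s^2+2\le2s^3$.
\end{proof}

\subsection*{Step 2 -- The restriction and its price}

Fix $f,n,d,k,s,\Delta$ as in Theorem~\ref{thm:main}, and fix the decomposition given by Lemma~\ref{lem:prod}. The polynomial $f$ depends on all the diagonal variables, so $s\ge n\ge3d$. Also $\Delta\ge1$. Put $q=\lfloor n^{1/4}\rfloor$. Taking $\gamma\le1/5000$, we have
\begin{equation}\label{eq:par}
\log q\ \ge\ \tfrac15\log n\ \ge\ 1000\,k^2\log(3d)
\qquad\text{and}\qquad d(2q+1)\le\sqrt n .
\end{equation}

\paragraph*{The restriction.} For each $c\in[d]$, choose vertices $o_c,\ \alpha_{c,1},\ldots,\alpha_{c,q},\ \beta_{c,1},\ldots,\beta_{c,q}$ of $[n]$. All choices are uniform and independent. For $a,b\in[q]$, define
\[
u_{c,a}=x_{o_c,\,\alpha_{c,a}},\qquad
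w_{c,a,b}=x_{\alpha_{c,a},\,\beta_{c,b}},\qquad
v_{c,b}=x_{\beta_{c,b},\,o_c}.
\]
For $P\subseteq X$, let $\mu_c^P(a,b)$ be $1$ if exactly one of $u_{c,a}$ and $v_{c,b}$ lies in $P$, and $0$ otherwise. Let
\[
Z_c^P=\frac1{q^2}\sum_{a,b\in[q]}2^{-\mu^P_c(a,b)} .
\]

\begin{lemma}\label{lem:good}
The vertices can be chosen so that they are all distinct, and $\prod_{c=1}^dZ_c^{P_i}\le4m\,(8/9)^d$ for every $i\in[m]$.
\end{lemma}

\begin{proof}
Fix a balanced set $P$ and let $p=|P|/|X|$. Say that two variables \emph{differ} if exactly one of them is in $P$. Let $i_1,i_2,i_3,i_4$ be independent uniform vertices, and let $\theta$ be the probability that $x_{i_1,i_2}$ and $x_{i_2,i_3}$ differ.

The variables $x_{i_1,i_2}$ and $x_{i_3,i_4}$ are independent, so they differ with probability $2p(1-p)\ge4/9$. When they do, one of them differs from $x_{i_2,i_3}$. Hence $2\theta\ge4/9$.

For fixed $c,a,b$, the pair $(v_{c,b},u_{c,a})$ has the same distribution as $(x_{i_1,i_2},x_{i_2,i_3})$. So $\E[Z_c^P]=1-\theta/2\le8/9$. The quantities $Z_1^P,\ldots,Z_d^P$ are independent. By Markov's inequality, their product exceeds $4m(8/9)^d$ with probability at most $1/(4m)$.

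Thus the required inequality fails for some $P_i$ with probability at most $1/4$. By~\eqref{eq:par}, two of the chosen vertices coincide with probability at most $1/2$.
\end{proof}

Fix such a choice. The variables defined above now form $3d$ disjoint \emph{blocks}
\[
U_c=\{u_{c,a}\}_a,\qquad V_c=\{v_{c,b}\}_b,\qquad W_c=\{w_{c,a,b}\}_{a,b}\qquad(c\in[d]).
\]
Set all other variables to zero. We keep the names $f,G_i,G'_i$ for the restricted polynomials.

Let $\mc B$ be the set of blocks. For a polynomial $g$ and a set $S\subseteq\mc B$, let $g_S$ be the part of $g$ consisting of the monomials that have degree exactly one in each block of $S$ and degree zero in the other blocks. We identify $g_{\mc B}$ with its coefficient tensor, which has one index for each block. We place these indices in $\R^d$ at
\[
y(W_c)=e_c,\qquad y(U_c)=y(V_c)=-e_c,
\]
where $e_1,\ldots,e_d$ is the standard basis. Let $T=f_{\mc B}$.

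Say that $S\subseteq\mc B$ \emph{separates} $c$ if it contains exactly one of $U_c$ and $V_c$. For each $i$, we have
\[
(G_iG_i')_{\mc B}=\sum_{S\subseteq\mc B}(G_i)_S\,(G'_i)_{\mc B\setminus S}=A_i+B_i ,
\]
where $A_i$ collects the terms in which $S$ separates at most $d/8$ values of $c$, and $B_i$ collects the rest. Thus $T=\sum_{i=1}^m(A_i+B_i)$.

\begin{lemma}\label{lem:prices}
If $\gamma$ is a small enough absolute constant, then for every $i\in[m]$:
\begin{enumerate}
\item $H(T)=4d\log q$;
\item $H(A_i)\le4d\log q-d/25+\log(4m)$;
\item $H(B_i)\le4d\log q-d$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Lemma~\ref{lem:prices}]
All indices lie in the set $Y=\{\pm e_1,\ldots,\pm e_d\}$. The expected maximum of $2d$ standard Gaussians is at most $\sqrt{2\ln(2d)}$, so $\delta(Y)\le3\sqrt{\log(2d)}$. The bound in Part 2 is larger than the bound in Part 3. By item 4 of Theorem~\ref{thm:price},
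\[
4d\log q\ \le\ 4d\log q-\frac d{25}+\log(4m)+3\sqrt{\log(2d)}\,\log(2m).
\]
Hence $d/25\le4\sqrt{\log(2d)}\,\log(4m)$. Finally, $\log(4m)\le2+(\Delta+1)\log s\le4\Delta\log s$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:prices}}

\subsubsection*{Part 1: The restricted polynomial has high price}

The monomials of $f_{\mc B}$ have degree $3d$, so they come from $\chi_{n,3d}$. In the graph of surviving variables, the only cycles are the triangles $o_c\to\alpha_{c,a}\to\beta_{c,b}\to o_c$. Two triangles with the same $c$ share the vertex $o_c$. A family of disjoint cycles on $3d$ vertices therefore consists of one triangle for each $c$, and its sign is positive. This shows that
\[
T=\prod_{c=1}^d\ \sum_{a,b\in[q]}u_{c,a}\,w_{c,a,b}\,v_{c,b}.
\]
As a placed tensor, the $c$th factor is a wire of dimension $q^2$ between $e_c$ and $-e_c$. Its price is $4\log q$, and prices add over the $d$ factors. \qed

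\subsubsection*{Part 2: Terms that separate few pairs have low price}

Write $A=A_i$ and $P=P_i$. Consider a monomial of $(G_i)_S(G_i')_{\mc B\setminus S}$. Its variables from the blocks in $S$ lie in $P$, and its other variables lie outside $P$. So if a monomial of $A$ contains $u_{c,a_c}$ and $v_{c,b_c}$ for $c\in[d]$, then
\begin{equation}\label{eq:sparse}
\sum_{c=1}^d\mu^P_c(a_c,b_c)\le d/8 .
\end{equation}

We compute $A$ by a star. The centre is at the origin and holds the tensor $A$. It has an edge of length $1$, with alphabet $[q]^2$, to each of the $2d$ points $\pm e_c$. The vertex at such a point copies the symbol on its edge to its output indices. The live assignments are exactly the monomials of $A$.

On the edge to $e_c$, give each symbol the cost $2\log q$. On the edge to $-e_c$, give the symbol $(a,b)$ the cost
\[
\log(q^2Z^P_c)+\mu_c^P(a,b).
\]
By the definition of $Z_c^P$, the sum of $2^{-\text{cost}}$ is $1$ on every edge. By~\eqref{eq:sparse} and Lemma~\ref{lem:good}, a live assignment has total cost at most
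\[
4d\log q+\log\prod_cZ_c^P+\frac d8\ \le\ 4d\log q+\log(4m)-d\Big(\log\frac98-\frac18\Big).
\]
Since $\log(9/8)-1/8>1/25$, Lemma~\ref{lem:kraft} gives the claim. \qed

\subsubsection*{Part 3: Terms that separate many pairs have low price}

Write $B=B_i$, and assume $B\neq0$.

\paragraph*{Expansion into small factors.} Apply Lemma~\ref{lem:four} to $G_i$ and to $G_i'$, with $D_0=3d$. Let $\mc Q$ be the union of the two resulting sets. The two circuits have size at most $2s^3$, and $3d\le s$. So $|\mc Q|\le s^{c_0}$ for an absolute constant $c_0$. Take $\gamma\le1/(2240c_0)$. Then $s\le n^{\gamma\sqrt k}$ and~\eqref{eq:par} give
\begin{equation}\label{eq:Q}
\log|\mc Q|\ \le\ \frac{\sqrt k\,\log q}{448}.
\end{equation}

Call a partition $\mc J$ of $\mc B$ into non-empty parts \emph{admissible} if
\begin{itemize}
\item it has at most $14d/k$ parts, each containing at most $k$ blocks, and
\item for more than $d/8$ values of $c$, the blocks $U_c$ and $V_c$ lie in different parts.
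\end{itemize}
If $Q_1,\ldots,Q_r$ are homogeneous and their degrees sum to $|S|$, then $(Q_1\cdots Q_r)_S$ is the sum of the products $\prod_j(Q_j)_{J_j}$ over all ordered partitions $(J_1,\ldots,J_r)$ of $S$ with $|J_j|=\deg Q_j$.

Expand each term $(G_i)_S(G_i')_{\mc B\setminus S}$ of $B$ in this way, using Lemma~\ref{lem:four}. Every resulting partition of $\mc B$ refines $\{S,\mc B\setminus S\}$, and has at most $2+12d/k\le14d/k$ parts. So it is admissible. Hence there are scalars $\lambda(\cdot)$ such that
\begin{equation}\label{eq:B}
B=\sum_{\mc J\text{ admissible}}\ \sum_{Q:\mc J\to\mc Q}\lambda(\mc J,Q)\prod_{J\in\mc J}Q(J)_J .
\end{equation}

\paragraph*{Admissible partitions give short wires.} Let $\omega(U_c)=\omega(V_c)=1$ and $\omega(W_c)=2$, so that a block $E$ has $q^{\omega(E)}$ variables. For each non-empty $J\subseteq\mc B$ with $|J|\le k$, define
\[
F_J=\sum_{E\in J}\omega(E)\,y(E),\qquad z_J=\frac{F_J}{2k}.
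\]
The vector $F_J$ has at most $k$ non-zero coordinates, each of absolute value at most $2$. Thus $\|z_J\|\le1/\sqrt k$.

For a unit vector $y$, the inequality $\sqrt{1+t}\le1+t/2$ gives $\|y-z\|\le1-\langle y,z\rangle+\|z\|^2/2$. Since $\sum_{E\in J}\omega(E)\le2k$, we get
\[
\sum_{E\in J}\omega(E)\|y(E)-z_J\|\ \le\ \sum_{E\in J}\omega(E)-\langle F_J,z_J\rangle+k\|z_J\|^2
\ =\ \sum_{E\in J}\omega(E)-\frac{\|F_J\|^2}{4k}.
\]

If $J$ contains exactly one of $U_c$ and $V_c$, then the $c$th coordinate of $F_J$ is $\pm1$. In an admissible partition, this happens for two parts for each of more than $d/8$ values of $c$. So $\sum_{J\in\mc J}\|F_J\|^2\ge d/4$, and
\begin{equation}\label{eq:short}
\sum_{J\in\mc J}\sum_{E\in J}\omega(E)\|y(E)-z_J\|\ \le\ 4d-\frac d{16k}.
\end{equation}

\paragraph*{The network.} We build one network for the whole sum~\eqref{eq:B}. It has a centre at the origin, a \emph{hub} at $z_J$ for every non-empty $J\subseteq\mc B$ with $|J|\le k$, and a \emph{terminal} at $y(E)$ for every block $E$. Hub $J$ is joined to the centre by an edge with alphabet $\mc Q\cup\{\bot\}$. It is joined to each terminal $E\in J$ by an edge with alphabet $E\cup\{\bot\}$. An edge is \emph{idle} if it carries $\bot$, and \emph{active} otherwise.

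The vertex tensors are as follows. All entries not mentioned are zero.
\begin{itemize}
\item The centre has entry $\lambda(\mc J,Q)$ when its active edges are those to the parts of an admissible partition $\mc J$, and the edge to each $J\in\mc J$ carries $Q(J)$.
\item Hub $J$ has entry $1$ when all its edges are idle. When all its edges are active, its entry is the coefficient, in the polynomial on its central edge, of the product of the variables on its other edges.
\item Terminal $E$ has one output index, ranging over $E$. Its entry is $1$ when exactly one of its edges is active and that edge carries the value of the output index.
\end{itemize}
By~\eqref{eq:B}, the network computes $B$. In a live assignment, the active edges are exactly the edges incident to the hubs of some admissible partition $\mc J$.

\paragraph*{The costs.} Let $L\ge2$ be the number of edges. There are at most $(3d)^k$ hubs, so $L\le(k+1)(3d)^k\le(3d)^{2k}$. Every edge has length at most $2$.

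Give $\bot$ the cost $-\log(1-1/L)$, which is at most $2/L$. On an edge with $t$ other symbols, give each of them the cost $\log t+\log L$. The sum of $2^{-\text{cost}}$ is then $1$ on every edge. For a live assignment, the sum of length times cost has four contributions.
\begin{itemize}
\item The terms $\log t$ on active edges to terminals contribute at most $(4d-\frac d{16k})\log q$, by~\eqref{eq:short}.
\item The terms $\log t$ on active central edges contribute at most $\frac{14d}k\cdot\frac1{\sqrt k}\cdot\log|\mc Q|$. By~\eqref{eq:Q}, this is at most $\frac d{32k}\log q$.
\item There are at most $6d$ active edges, so the terms $\log L$ contribute at most $24dk\log(3d)$.
\item The idle edges contribute at most $4$.
\end{itemize}
By Lemma~\ref{lem:kraft},
\[
H(B)\ \le\ 4d\log q-\frac d{32k}\log q+24dk\log(3d)+4 .
\]
By~\eqref{eq:par}, the subtracted term is at least $31dk\log(3d)$. Since $7dk\log(3d)\ge d+4$, we conclude that $H(B)\le4d\log q-d$. \qed

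\end{document}
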